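# Failure of the energy equality for Leray–Hopf solutions of the forced Navier–Stokes and power-law equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Leray–Hopf solutions of the three-dimensional Navier–Stokes equations, at fixed viscosity and with smooth initial data, whose energy inequality is strict. The force can be arbitrarily small in either class of Leray's theory, $L^1_tL^2_x$ or $L^2_tH^{-1}_x$. In the first class it can be chosen to do no work at any time, while almost all the initial energy concentrates at a point and disappears. In that class we also show that the criteria of Lions, Shinbrot and Beirão da Veiga–Yang are sharp, as is Ladyzhenskaya's exponent $11/5$ for power-law fluids.

## 1. Introduction

Let $\nu>0$ and let $\nabla^s$ denote the symmetric gradient. On $\mathbb R^3$ consider
$$\partial_tu+u\cdot\nabla u-\operatorname{div}S(u)+\nabla P=f,\qquad \operatorname{div}u=0,\qquad S(u)=2\nu|\nabla^su|^{m-2}\nabla^su. \tag{1}$$
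The case $m=2$ is the Navier–Stokes system. A *Leray–Hopf solution* is a distributional solution $u\in L^m_{\rm loc}([0,\infty);W^{1,m})$ that is weakly continuous into $L^2$ and satisfies
$$\tfrac12\|u(t)\|_2^2+2\nu\int_{t'}^t\|\nabla^su\|_m^m\le\tfrac12\|u(t')\|_2^2+\int_{t'}^t\langle f,u\rangle \tag{2}$$
for $t'=0$ and almost every $t'>0$, and all $t\ge t'$. For $m=2$ such solutions exist whenever $f\in L^1_tL^2_x+L^2_tH^{-1}_x$ [So]. Whether (2) can be strict is a classical question; see [DR, PG].

### Previous results

Equality holds in (2) under each of the following conditions.

- $m=2$ and $u\in L^p_tL^q_x$ with $2/p+2/q=1$ and $q\ge4$ (Prodi and Lions [Li] for $p=q=4$; Shinbrot [Sh]).
- $m=2$ and $u\in L^3_tB^{1/3}_{3,c_0}$, in particular $u\in L^3_tH^{5/6}$ [CCFS].
- $\nabla u\in L_t^{5q/(5q-6)}L^q_x$ with $q>9/5$ (Berselli–Chiodaroli [BC] for $m=2$ and $q\le3$; Beirão da Veiga–Yang [BY] in general).
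- $m\ge11/5$ (Ladyzhenskaya [La]).

Refinements are in [LS, CL1]. A force in $L^1_tL^2_x$ does not affect these criteria, since the regularizations of $u$ used to prove them converge weakly-$*$ in $L^\infty_tL^2_x$.

The strongest counterexample I know is due to Cheskidov and Luo [CL2]. They obtain an energy jump with $f\in L_t^{2-\varepsilon}H_x^{-1}$, outside Leray's theory, and prove sharpness of the first two criteria in that enlarged setting. They leave $f\in L^2_tH^{-1}_x$ open.

The convex integration solutions of [BV] are not known to lie in $L^2_tH^1_x$. Forces in $L^1_tL^2_x$ can produce non-uniqueness [ABC] and blow-up [GG], but those examples do not exhibit an energy defect. In the recent blow-up with smooth force [OA], the energy of the collapsing core tends to zero; see [PG].

### New results

**Theorem 1.** Let $0\le D<1$, $\frac32<m<\frac{11-3D}{5-D}$ and $0<\varepsilon_0<1$. Fix a ball, and finitely many triples $(p,q,\sigma)\in[1,\infty)\times[1,\infty]\times[0,3]$ with
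$$\frac{5-D}{2p}+\frac{3-D}{q}>\sigma+\frac{3-D}2. \tag{3}$$
There are $T>0$, a force $f$ and an axisymmetric Leray–Hopf solution $u$ of (1), both supported in the ball and zero for $t\ge T$, with these properties.

1. On $[0,T)$, $u$ is $C^\infty$ in $x$ and $C^1$ in $t$. If $m=2$, then $u$ and $f$ are smooth on $\mathbb R^3\times[0,T)$.
2. $\|f\|_{L^1_tL^2_x}\le\varepsilon_0$ and $\langle f(t),u(t)\rangle=0$ for all $t$. Also $f\in L^{1+\kappa}_tL^2_x$ for some $\kappa>0$.
3. $\|u(0)\|_2=1$, and $\|u(t)\|_2\to E_*\ge1-\varepsilon_0$ as $t\uparrow T$. Thus (2) is strict, by $E_*^2/2$, whenever $t'<T\le t$.
4. As $t\uparrow T$, $|u(t)|^2dx$ converges weakly to $E_*^2$ times a Dirac mass if $D=0$, and to $E_*^2$ times the natural measure on a Cantor set of dimension $D$ otherwise.
5. $u\in L^p_tW^{\sigma,q}_x$ for each chosen triple.

The value $m=2$ is allowed for every $D<1$. Because of the compact support, the theorem also holds on the torus and in any domain with no-slip boundary condition.

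**Corollary 2.** With forces in $L^1_tL^2_x$, the energy equality fails for some Leray–Hopf solution in each of the following cases.

- (a) $m=2$ and $u\in L^p_tL^q_x$, for any given $p<\infty$ and $q$ with $2/p+2/q>1$.
- (b) $m=2$ and $u\in L^3_tW^{\sigma,3}\cap L^3_tH^{\sigma+1/2}$, for any given $\sigma\in[0,1/3)$.
- (c) $m$ is any number in $(3/2,11/5)$ and $\nabla u\in L^p_tL^q_x$, for any given $q\ge9/5$ and $p<5q/(5q-6)$.
- (d) $m$ is any number in $(3/2,11/5)$ and $u\in L_t^{3q/(2q-3)}W^{1/3,q}$, for any given $q\in(3/2,3)$.

*Proof.* In (3), take $D$ close to $1$ for (a), and $D=0$ for the other cases. ∎

So the exponents in all four criteria above are sharp. The open problem posed in [BY] asks whether the condition in (d) implies the energy equality for $3/2<q<9$. For forces in $L^1_tL^2_x$ the answer is no.

**Theorem 3.** Let $m=2$ and $\varepsilon_0>0$. There are $T>0$, a force $f$ and a Leray–Hopf solution $u$ on $\mathbb R^3$, bounded on $\mathbb R^3\times[0,t]$ for each $t<T$, such that $u(0)\in C_c^\infty$, $4\le\|u(0)\|_2\le5$ and
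$$\|f\|_{L^2_t\dot H^{-1}_x}+\|\nabla u\|_{L^2(0,T;L^2)}+\|u(T)\|_2\le\varepsilon_0 .$$
In particular, for small $\varepsilon_0$, (2) is strict for $t'=0$ and $t=T$.

For $m=2$, in both theorems, weak–strong uniqueness [So, Thm. V.1.5.1] and weak continuity force every Leray–Hopf solution with the same data to equal $u$ on $[0,T]$. Hence *no* Leray–Hopf solution with these data satisfies the energy equality.

Our forces are singular at time $T$. The problem for smooth or zero force is not settled here.

### The mechanism

We repeat the following nearly inviscid cycle.

1. A thin sleeve of swirling fluid surrounds a slender core at rest. The low pressure inside makes the core contract along its axis, and the energy passes into axial motion.
2. The pieces of the core slide past one another, so the contraction becomes an expansion.
3. The expanding core stretches a new sleeve, planted with tiny energy. The sleeve absorbs the energy and stops the core.
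4. The new sleeve has almost no mass, so a small force can shorten it. It now encloses a smaller core.

The idea of a self-replicating cascade comes from Tao [Ta] and [CL2]. We also use the classical slender-vortex approximation, and layered flows in the spirit of Brenier's generalized flows [Br].

## 2. Column flows

Use cylindrical coordinates $(r,\theta,z)$ and put $y=r^2/2$, so that $dx=dy\,d\theta\,dz$. A *state* is a pair $X=(w,v)$ of functions in $L^2(dy\,dz)$. We write $\|\cdot\|$ for this norm.

A *column flow* is a smooth, compactly supported pair $(w,v)$ on $[0,\infty)\times\mathbb R\times[0,t_*]$, with $v=0$ near $y=0$ and $\int_0^\infty w\,dy=0$. Set
$$\psi=\int_0^yw\,dy',\qquad D_t=\partial_t+w\partial_z-\psi_z\partial_y,\qquad P=-\int_y^\infty\frac{v^2}{2y'}\,dy',$$
$$F=D_tw+P_z,\qquad G=y^{-1/2}D_t(y^{1/2}v).$$
The *cost* of the flow is $\int_0^{t_*}(\|F\|+\|G\|)\,dt$.

The field $U=U_re_r+ve_\theta+we_z$, with $U_r=-\psi_z/r$, is divergence free. It is smooth because $\psi/y$ is smooth. Since $\partial_rP=v^2/r$,
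$$\partial_tU+U\cdot\nabla U+\nabla P=(D_tU_r)e_r+Ge_\theta+Fe_z. \tag{4}$$
The radial term will be made small by making the column slender.

The isometry
$$\Lambda_{a,l}X(y,z)=(al)^{-1/2}X(y/a,z/l)$$
maps column flows to column flows of the same cost, if durations are multiplied by $l\sqrt{al}$. The time reversal $(w,v)(t)\mapsto(-w,v)(t_*-t)$ also preserves cost.

**Conventions.** All objects depend on a sufficiently small parameter $\varepsilon$. Constants $C$ may depend on the other, fixed, parameters, but *exponents $K$ are absolute*. A family of flows is *tame* if:

- its duration lies in $[\varepsilon^K/C,C]$;
- it is supported in $\{|z|\le C,\ y\le C\varepsilon^{-K}\}$, and $v=0$ for $y\le\varepsilon^K/C$;
- its $C^4$ norm is at most $C\varepsilon^{-K}$.

Write $X\rightsquigarrow Y$ if some tame flow of cost $O(\varepsilon)$ starts within $O(\varepsilon)$ of $X$ and ends within $O(\varepsilon)$ of $Y$.

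Fix a smooth nondecreasing $\Theta$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$. All cutoffs are built from $\Theta$ and take values in $[0,1]$. Let $\chi$ be a cutoff equal to $1$ on $[-2,2]$ and supported in $[-4,4]$.

**Lemma 4 (gluing).** Suppose $X^0\rightsquigarrow\dots\rightsquigarrow X^4$, where $X^0$ and $X^4$ are tame as constant flows. Then some tame flow of cost $O(\varepsilon)$ equals $X^0$ near its initial time and $X^4$ near its final time. It is supported in any strip $|z|\le C$ that supports the given flows and these two states.

*Proof.* We have $(F,G)=\partial_tX+\mathcal N(X)$, where $\mathcal N$ contains no time derivative. Both terms are $O(\varepsilon^{-K})$ in $L^2$ for the given flows, and so is $\mathcal N$ on convex combinations of tame time slices. Let $\tau$ be a sufficiently high power of $\varepsilon$.

Make each flow stationary near its initial time by replacing $t$ with $t\Theta(t/\tau)$, and do the same at its final time. This costs $O(\tau\varepsilon^{-K})$. Join consecutive end states $X,X'$ by $X+\Theta(t/\tau)(X'-X)$, $0\le t\le\tau$. This costs $O(\|X'-X\|+\tau\varepsilon^{-K})=O(\varepsilon)$. ∎

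Next we stack layers of fluid moving with different axial velocities. Let $h_j\ge0$ and $w_j$, $1\le j\le N$, be smooth functions of $(z,t)$, supported in $|z|\le C$, with
$$\partial_th_j+\partial_z(h_jw_j)=0. \tag{5}$$
Let $B\ge2$ bound $N$ and their $C^4$ norms, and let $0<\eta\le B^{-3}$. Put $H_j=h_1+\dots+h_j+j\eta$ and $H_0=0$. The $j$-th *layer* is $\{H_{j-1}<y<H_j-\eta\}$, and the $j$-th *gap* is $\{H_j-\eta\le y\le H_j\}$. With $w_{N+1}=0$, define
$$w^0=w_1+\sum_{j=1}^N(w_{j+1}-w_j)\,\Theta\Big(1+\frac{y-H_j}\eta\Big). \tag{6}$$

**Lemma 5 (layers).**

(i) In layer $j$ we have $w^0=w_j$ and $D_tw^0=\partial_tw_j+w_j\partial_zw_j$. In the gaps, $|w^0|+|D_tw^0|\le CB^3$. For $y\ge H_N$, $w^0=0$.

(ii) Put $Q=\int_0^\infty w^0dy$ and $w=w^0-\eta Q\,\Theta'(\eta y-1)$. Then $\int w\,dy=0$, and $w=w^0$ for $y\le H_N$. The $L^2$ norms of $w$ and $D_tw$ outside the layers are at most $CB^6\eta^{1/2}$.

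*Proof.* In (i), only the gap estimate needs proof. In gap $j$ let $\xi=1+(y-H_j)/\eta$. Then
$$\psi=\sum_{i\le j}h_iw_i+\eta E(\xi,z,t),$$
where $E$ is a linear combination of $w_1,\dots,w_{j+1}$ whose coefficients are bounded and depend only on $\xi$. Differentiating in $z$ at fixed $\xi$ and using (5) gives
$$\psi_z+w^0\partial_zH_j=-\partial_tH_j+\eta E_z.$$
Hence $D_t\xi=-E_z=O(B^2)$. Since $w^0=w_j+(w_{j+1}-w_j)\Theta(\xi)$ in this gap, (i) follows.

The part of the gaps in $|z|\le C$ has area $O(B\eta)$. The term added in (ii) is supported in $\eta^{-1}\le y\le2\eta^{-1}$, above $H_N$, on a set of area $O(1/\eta)$. There $\psi=Q(1-\Theta(\eta y-1))$. As $\|Q\|_{C^1}\le CB^3$, we get $|w|+|D_tw|\le CB^6\eta$ on that set. This proves (ii). ∎

In Section 3 we have $B=C\varepsilon^{-K}$ and take $\eta=\varepsilon^2B^{-12}$. Then $w$ is tame and the errors in (ii) are $O(\varepsilon)$.

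## 3. One cycle

Let $\chi_\varepsilon$ be a cutoff equal to $1$ for $|z|\le1-2\varepsilon^2$ and to $0$ for $|z|\ge1-\varepsilon^2$. Put $A_\varepsilon(z)=\chi_\varepsilon(z)\sqrt{1-z^2}$. Then $(A_\varepsilon^2)'$ is bounded uniformly in $\varepsilon$, and equals $-2z$ for $|z|\le1-2\varepsilon^2$.

A *profile* is a function $\phi\in C_c^\infty((-1,0))$ with $\int\phi^2=2$. With $d=\varepsilon^4$, define the sleeve and core states
$$\Sigma^\phi_\varepsilon=(0,v_\varepsilon),\qquad v_\varepsilon=(yd)^{-1/2}\phi\Big(\frac{y-1}d\Big)A_\varepsilon(z),\qquad \mathsf K^\pm=\big(\pm2z\,\mathbf 1_{(0,1)\times(-1,1)},\,0\big).$$
Note that $\|\Sigma_\varepsilon^\phi\|^2\to8/3=\|\mathsf K^\pm\|^2$.

**Lemma 6 (contraction).** If $\rho$ is a fixed positive multiple of $\varepsilon^2$, then $\Sigma_\varepsilon^\phi\rightsquigarrow\Lambda_{1/\rho,\rho}\mathsf K^-$, by a flow supported in $|z|\le4$.

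*Proof.* For $0\le t\le\sqrt{1-\rho}$ put $L=1-t^2$, $Y=Ly$ and $\zeta=z/L$. Then $dY\,d\zeta=dy\,dz$. Let $h$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $|\zeta|\le1+\varepsilon^2$. Apply Lemma 5 with one layer,
$$h_1=h(\zeta)/L,\qquad w_1=\dot L\,\zeta\chi(\zeta).$$
These satisfy (5). The layer is $\{0<Y<h(\zeta)\}$. In it $\psi=y\dot L\zeta$, so $D_tY=D_t\zeta=0$ and $D_tw=-2\zeta$.

Set $v=L^{1/2}v_\varepsilon(Y,\zeta)$. This is supported in the layer, and $y^{1/2}v$ depends only on $(Y,\zeta)$. Hence $G=0$. The pressure is
$$P=-LA_\varepsilon^2(\zeta)\Pi(Y),\qquad \Pi(Y)=\int_Y^\infty\phi^2\Big(\frac{Y'-1}d\Big)\frac{dY'}{2d\,Y'^2}.$$
The function $\Pi$ is bounded, vanishes for $Y\ge1$, and equals $1+O(d)$ for $Y\le1-d$. So $P=0$ outside the layer, and in the layer
$$F=-2\zeta-(A_\varepsilon^2)'(\zeta)\Pi(Y).$$
This is $O(d)$ where $|\zeta|\le1-2\varepsilon^2$ and $Y\le1-d$. It is $O(1)$ on the rest of the layer, which has area $O(\varepsilon^2)$. The cost is therefore $O(\varepsilon)$.

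The initial state is $\Sigma_\varepsilon^\phi$. At the final time $L=\rho$, $\dot L=-2+O(\rho)$ and $\|v\|=O(\rho^{1/2})$, which gives the stated final state. ∎

**Lemma 7 (crossing).** $\mathsf K^-\rightsquigarrow\mathsf K^+$, by a flow supported in $|z|\le4$.

*Proof.* Divide $[-1,1]$ into $N=\lceil1/\varepsilon\rceil$ equal intervals with midpoints $z_j$. Take $v=0$ and apply Lemma 5 for $0\le t\le1$ with
$$h_j=\chi_\varepsilon\big(N(z-(1-2t)z_j)\big),\qquad w_j=-2z_j\chi(z).$$
Then $F=0$ in every layer, so the cost is $O(\varepsilon)$.

At $t=0$ and $t=1$ the $h_j$ have disjoint supports. At these times the union of the layers differs from $(0,1)\times(-1,1)$ by a set of area $O(\varepsilon^2+N\eta)=O(\varepsilon^2)$. On the layers, $|w+2z|\le2/N$ at $t=0$, and $|w-2z|\le2/N$ at $t=1$. ∎

Let $b\in\{1,2\}$ and $0<\lambda<1/4$, and put $\sigma_1=1$, $\sigma_2=-1$. If $\phi$ is a profile, then so is
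$$\tilde\phi(\xi)=(b\lambda)^{-1/2}\sum_{j=1}^b\phi(\xi/\lambda+2j-2).$$

**Lemma 8 (shortening and splitting).** By a flow supported in $|z|\le20$,
$$\Sigma^{\tilde\phi}_\varepsilon\rightsquigarrow b^{-1/2}\sum_{j=1}^b(\Lambda_{1,\lambda}\Sigma_\varepsilon^\phi)(y,z-10\sigma_j).$$

*Proof.* In the $(\xi,z)$-plane consider the disjoint rectangles $[-(2j-1)\lambda,-(2j-2)\lambda]\times[-1,1]$, $j\le b$. There is a smooth Hamiltonian $H(\xi,z,s)$, independent of $\varepsilon$ and supported in $|\xi|\le2$, $|z|\le20$, whose flow $\dot z=H_\xi$, $\dot\xi=-H_z$ acts on the $j$-th rectangle at time $1$ by
$$(\xi,z)\mapsto(\xi/\lambda+2j-2,\ \lambda z+10\sigma_j).$$
Indeed, first translate the rectangles in $z$, and then deform each through area-preserving affine maps. They stay disjoint, so we may cut off their quadratic Hamiltonians and add them.

Let $\Phi(\xi,z,s)$ be the function $\tilde\phi(\xi)A_\varepsilon(z)$ transported by this flow. The gradient of $\Phi^2$ is bounded uniformly in $\varepsilon$. For $0\le t\le\varepsilon$ and $\xi=(y-1)/d$, set
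$$\psi=\frac d\varepsilon H(\xi,z,t/\varepsilon),\qquad w=\psi_y,\qquad v=(yd)^{-1/2}\Phi(\xi,z,t/\varepsilon).$$
Then $G=0$, and $v$ has exactly the required initial and final values.

The function $w$ is supported on a set of area $O(d)=O(\varepsilon^4)$, with $|w|\le C\varepsilon^{-1}$ and $|D_tw|\le C\varepsilon^{-2}$. So $\|w\|=O(\varepsilon)$ and $\|D_tw\|=O(1)$. From $P=-\int_\xi^\infty\Phi^2/(2y^2)\,d\xi'$ we get $\|P_z\|=O(1)$. Since the duration is $\varepsilon$, the cost is $O(\varepsilon)$. ∎

Fix a profile $\phi$ and write $\Sigma_\varepsilon=\Sigma_\varepsilon^\phi$.

**Proposition 9.** Fix $b\in\{1,2\}$, $a,l\in(0,\frac12)$ and $c_0\in(0,1)$. Put $R=10/a$. There is a tame column flow $X^\varepsilon$ of cost $O(\varepsilon)$, supported in $|z|\le2R$, which equals $\Sigma_\varepsilon$ near its initial time and, near its final time,
$$b^{-1/2}\sum_{j=1}^b(\Lambda_{a,l}\Sigma_{c_0\varepsilon})(y,z-R\sigma_j).$$

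*Proof.* Take $\rho=\varepsilon^2$ and $\lambda=al$. Then
$$\Sigma_\varepsilon\rightsquigarrow\Lambda_{1/\rho,\rho}\mathsf K^-\rightsquigarrow\Lambda_{1/\rho,\rho}\mathsf K^+=\Lambda_{a,1/a}\Lambda_{1/(a\rho),a\rho}\mathsf K^+\rightsquigarrow\Lambda_{a,1/a}\Sigma^{\tilde\phi}_{c_0\varepsilon}.$$
These steps are Lemma 6, a rescaling of Lemma 7, and a rescaled time reversal of Lemma 6. The rescalings preserve tameness. Lemma 8, rescaled by $\Lambda_{a,1/a}$, leads to the stated final state. Now apply Lemma 4. ∎

## 4. Proof of Theorem 1

### An inviscid cascade

Fix an absolute $K$ for which $X^\varepsilon$ is tame and the following quantities are at most $C\varepsilon^{-K}$ at all times: the Cartesian $C^3$ norms of $U_re_r$ and $ve_\theta+we_z$, and the $L^2$ norms of $F$, $G$ and $D_tU_r$.

If $D=0$, take $b=1$ and $l=1/4$. Otherwise take $b=2$ and $l=2^{-1/D}$. Let $\beta\in(0,1)$ be small, and put
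$$\gamma=\frac{3-D}2,\qquad a=l^{2+2\beta},\qquad c_0=l^{\beta/(K+1)},\qquad \ell_n=l^n,\qquad\varepsilon_n=c_0^n,$$
$$V_n=(bal)^{-n/2}=\ell_n^{-\gamma-\beta},\qquad\tau_n=\ell_n/V_n.$$
Thus $\ell_n^\beta\varepsilon_n^{-K}=\varepsilon_n$.

Let $\mathcal C_n$ be the set of the $b^n=\ell_n^{-D}$ points $R\sum_{i=0}^{n-1}\sigma_{j_i}l^i$, with $1\le j_i\le b$. Distinct points of $\mathcal C_n$ are at least $2Rl^{n-1}>4R\ell_n$ apart. For large $n$, on consecutive intervals $I_n=[t_n,t_{n+1}]$, define
$$X(y,z,t)=V_n\sum_{c\in\mathcal C_n}X^{\varepsilon_n}\Big(\frac y{a^n},\frac{z-c}{\ell_n},\frac{t-t_n}{\tau_n}\Big).$$
Here $|I_n|$ is $\tau_n$ times the duration of $X^{\varepsilon_n}$, so $t_n\uparrow t_\infty<\infty$.

The summands have disjoint supports in $z$, so they do not interact. The cost on $I_n$ therefore equals that of $X^{\varepsilon_n}$. By Proposition 9, consecutive pieces agree and are stationary near each $t_n$, so $X$ is smooth.

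Let $U$ be the associated vector field and $g$ the right side of (4). The rescaling multiplies radial lengths by $\ell_n^{1+\beta}$ and the radial velocity by $V_n\ell_n^\beta$. The radial term in (4) thus has $L^1(I_n;L^2)$ norm at most $C\ell_n^\beta\varepsilon_n^{-K}=C\varepsilon_n$. We obtain
$$\int_{I_n}\|g\|_2\le C\varepsilon_n,\qquad \sup_{I_n}\|g\|_2\le C\tau_n^{-1}\varepsilon_n^{-K}\le C\ell_n^{-5},\qquad |I_n|\le C\ell_n^{1+\gamma}. \tag{7}$$
On $I_n$, $U$ is supported in $b^n$ balls of radius $C\ell_n$, and
$$|\operatorname{supp}U|\le C\ell_n^{2\gamma},\qquad\|\nabla^kU\|_\infty\le C\ell_n^{-\gamma-k-5\beta}\quad(0\le k\le3). \tag{8}$$

We have $\|U(t_n)\|_2^2=2\pi\|\Sigma_{\varepsilon_n}\|^2$ and $\big|\frac d{dt}\|U\|_2\big|\le\|g\|_2$. Hence $\|U(t)\|_2^2\to16\pi/3$ as $t\uparrow t_\infty$. On the other hand, $U(t)\rightharpoonup0$, because the measure of its support tends to zero.

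A translation and a fixed Euler rescaling $U\mapsto\varrho^{-3/2}U(x/\varrho,t/\varrho^{5/2})$ put all supports in the given ball. This changes only the constants.

### The viscous term

For $m\ge2$ we have $|\nabla S(U)|\le C|\nabla U|^{m-2}|\nabla^2U|$.

For $3/2<m<2$, let $e$ be an entry of $\nabla^sU$ and let $\iota>0$. Integration by parts gives
$$\int(\iota+|\nabla^sU|^2)^{m-2}|\nabla e|^2\le\int(\iota+e^2)^{m-2}|\nabla e|^2\le\frac1{2m-3}\int|e|^{2m-3}|\Delta e|.$$
This bounds the gradient of $(\iota+|\nabla^sU|^2)^{(m-2)/2}\nabla^sU$ in $L^2$, uniformly in $\iota$, and we let $\iota\to0$.

In both cases (8) yields, on $I_n$,
$$\|\operatorname{div}S(U)\|_2\le C\ell_n^{\gamma-1-(m-1)(\gamma+1+5\beta)}=C\ell_n^{\kappa_1-1-\gamma}, \tag{9}$$
where $\kappa_1=3\gamma+1-m(\gamma+1)-5\beta(m-1)$. The hypothesis on $m$ says exactly that $m<(3\gamma+1)/(\gamma+1)$. So $\kappa_1>0$ for small $\beta$.

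Put $\mathcal R=\|g\|_2+\|\operatorname{div}S(U)\|_2$. By (7) and (9), $\int_{I_n}\mathcal R\le C\ell_n^{\kappa_0}$ for some $\kappa_0>0$, and $\mathcal R\le C\ell_n^{-5}$ on $I_n$. Thus $\mathcal R\in L^{1+\kappa}$ for $0\le\kappa<\kappa_0/5$.

### Removing the work

Rename the time variable of $U$ as $s$, and start at $s_0=t_{n_0}$ with $n_0$ large. Let $\mathcal D=2\nu\|\nabla^sU\|_m^m$, so that $\mathcal D=-\langle\operatorname{div}S(U),U\rangle\le C\mathcal R$. Define $E$, $\alpha$ and a new time $t$ by
$$E(s)^{3-m}=1-(3-m)\int_{s_0}^s\|U\|_2^{1-m}\mathcal D,\qquad\alpha=\frac E{\|U\|_2},\qquad t(s)=\int_{s_0}^s\frac{ds'}{\alpha}.$$
For large $n_0$, $E$ decreases from $1$ to a limit $E_*\ge1-\varepsilon_0$. Also $1/C\le\alpha\le C$ and $|\alpha'|\le C\mathcal R$.

Put $T=t(t_\infty)$ and $u(t(s))=\alpha(s)U(s)$. Then $u$ solves (1) on $[0,T)$ with pressure $\alpha^2P$ and force
$$f=\alpha^2g+\alpha\alpha'U-\alpha^{m-1}\operatorname{div}S(U).$$
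We have $\|f\|_2\le C\mathcal R$, so $f\in L^{1+\kappa}_tL^2_x$, and $\|f\|_{L^1_tL^2_x}\le\varepsilon_0$ for large $n_0$. Since $\|u\|_2=E$, the classical energy identity gives
$$\langle f,u\rangle=\alpha EE'+\alpha^m\mathcal D=0 .$$

By (8) and interpolation, $\|U\|_{W^{\sigma,q}}\le C\ell_n^{2\gamma/q-\gamma-\sigma-5\beta}$ on $I_n$. So $u\in L^p_tW_x^{\sigma,q}$ if
$$\frac{1+\gamma}p+\frac{2\gamma}q>\sigma+\gamma+5\beta.$$
For small $\beta$ this holds for the chosen triples, by (3). It also holds for $(m,m,1)$, by the hypothesis on $m$.

Extend $u$ and $f$ by zero for $t\ge T$. Since $u(t)\rightharpoonup0$ as $t\uparrow T$, the extension is weakly continuous and solves (1) across $T$. In (2), equality holds if $t<T$ or $t'\ge T$. Otherwise the right side exceeds the left by $E_*^2/2$.

Finally, at each time in generation $n$ the $b^n$ cells carry equal energies, and their diameters tend to zero. This gives assertion 4 and completes the proof. ∎

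## 5. Proof of Theorem 3

In $L^2_t\dot H^{-1}$, errors must be small compared with the inverse of the velocity gradient, so we need a more accurate cycle. We make $v$ and $w_y$ vanish outside thin sets. Away from those sets, an oscillating field will absorb the axial force, as in one step of convex integration (compare [BV]).

In this section we drop the condition $\int w\,dy=0$, and put
$$\mathcal F=\int_0^yF\,dy',\qquad\mathcal G=\int_0^y\sqrt{y'}\,G\,dy'.$$
For a large absolute constant $J$, set
$$N=\lceil\varepsilon^{-3}\rceil,\quad\tau=\varepsilon^5,\quad\omega=\varepsilon^{-5},\quad d=\varepsilon^J,\quad\eta=d^2,\quad\mu=\varepsilon d^2 .$$
The notation $O_*(X)$ means $O(\varepsilon^{-K}X)$ with $K$ *independent of $J$*.

Let $A=A_d$, so that $\|A'\|_2^2\le C\log(1/d)$. Choose $\Xi\in C_c^\infty((-5,5))$ with $\Xi'(\xi)=\xi+i$ on the support of $\phi(\cdot+i)$, for $0\le i\le3$. Define
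$$\Phi_k(\xi,\zeta)=\frac{A(\zeta)}{\sqrt2}\sum_{i=0}^3\phi(\xi+i)\cos\Big(\omega\zeta+k(\xi+i)+\frac{i\pi}2\Big).$$
The four phase shifts give, for every $k$,
$$\int\Phi_k^2\,d\xi=2A^2,\qquad\int\Phi_k\,d\xi=\int\Xi'\Phi_k\,d\xi=0. \tag{10}$$
Put $\widetilde\Sigma_\varepsilon=\big(0,(yd)^{-1/2}\Phi_0((y-1)/d,z)\big)$. Again $\|\widetilde\Sigma_\varepsilon\|^2\to8/3$.

**Proposition 10.** Fix $a,l\in(0,\frac12)$ and $c_0\in(0,1)$. There are a tame flow from $\widetilde\Sigma_\varepsilon$ to $\Lambda_{a,l}\widetilde\Sigma_{c_0\varepsilon}$, with $\|(w,v)\|\le C$, and a closed set $\mathcal B$ outside which $v=w_y=0$, such that
$$\mu\int\Big(yw_y^2+yv_y^2+\frac{v^2}y\Big)+\frac1\mu\int\frac{\mathcal G^2}{y^2}+\frac1\mu\int_{\mathcal B}\frac{\mathcal F^2}y\le C\varepsilon. \tag{11}$$
The integrals are in $dy\,dz\,dt$.

*Proof.* **Step 1: the length of the core.** Given $(L_0,s_0,\rho)$, define a *half-cycle* by
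$$\ddot L=-\frac{2\alpha^2}{L_0s^3},\qquad L(0)=L_0,\qquad\dot L(0)=0,$$
$$\alpha=\Theta(L/\rho-1),\qquad s=s_0+(1-s_0)\Theta(t/\tau),\qquad k=\varepsilon^{-3/2}\Theta(3-L/\rho).$$
Run it until $L=\varepsilon$. Here $\alpha$, $s$ and $k$ will be the amplitude, relative length and radial frequency of the sleeve.

Multiplying the equation by $\dot L$ shows that, once $L\le\rho$,
$$\dot L^2=4-c_1\rho/L_0+e.$$
The constant $c_1>0$ is absolute, and $0\le e=O(\tau^2)$ is independent of $\rho$ and vanishes if $s_0=1$.

The first half-cycle has parameters $(1,1,\varepsilon)$. The second has parameters $(1/a,\,al,\,\rho)$ with $\rho=(\varepsilon+e/c_1)/a$, so that both have the same terminal speed $c\approx2$. In the sleeve of the second half-cycle we use the values of $d,\omega,A$ belonging to $c_0\varepsilon$. This affects only constants.

Run the first half-cycle forward and the second backward. Between them insert a *crossing interval*, with local time $|t|\le\varepsilon/c$, on which $L=\varepsilon\,\mathsf l(ct/\varepsilon)$. Here $\mathsf l$ is a fixed smooth function with $\mathsf l(x)\ge\max(|x|,\frac14)$, and $\mathsf l(x)=|x|$ for $|x|\ge\frac12$. Put $M=L$ before the crossing, $M=-ct$ during it, and $M=-L$ after it. Both $L$ and $M$ are smooth.

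**Step 2: the flow.** Let $\zeta=z/L$, and let $z_j$ be the midpoints of $N$ equal subintervals of $[-1,1]$. Let $h$ be a cutoff equal to $1$ on $|x|\le1+\tau$ and supported in $|x|\le1+2\tau$. Define $w^0$ by (6), with
$$h_j=\frac{1+7d}L\,h\Big(N\frac{z-Mz_j}L\Big),\qquad w_j=\Big(\dot Mz_j+\dot L\,\frac{z-Mz_j}L\Big)\chi(\zeta).$$
These satisfy (5), with $B=O_*(1)$. During the crossing take $(w,v)=(w^0,0)$.

In a half-cycle all the $w_j$ coincide. So $w^0=\dot L\zeta$ on the set $\{Ly\le1+7d,\ |\zeta|\le1+\tau/N\}$. With $\xi=(Ly-1)/d$, set
$$v=\alpha\,(L_0s_0\,yd)^{-1/2}\,\Phi_k(s\xi/s_0,\ \zeta/s),\qquad w=w^0+\partial_y\psi',$$
$$\psi'=d\,\frac{\dot s}s\,\zeta\,\chi_1(\zeta/s)\,\Upsilon(\xi)-s_0d\,\frac{\dot k}\omega\,\chi_2(\zeta)\,\Xi(\xi/s_0).$$
The auxiliary functions are as follows.

- $\chi_1$ equals $1$ on $[-1,1]$ and is supported in $|x|\le1+\tau/N$.
- $\chi_2$ equals $1$ on $|x|\le1-1/\omega$ and is supported in $[-1,1]$.
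- $\Upsilon$ is the mollification, at scale $d/\tau$, of the continuous piecewise linear function with corners at $\pm5,\pm6$ that equals $\xi$ on $[-5,5]$ and $0$ outside $[-6,6]$.

Both $v$ and $\psi'$ are supported in the *band* $\{|\xi|\le7,\ |\zeta|\le1+\tau/N\}$. In the band,
$$D_t\zeta=\psi'_\xi/d,\qquad D_t\xi=-\psi'_\zeta/d. \tag{12}$$
The flow is tame, is bounded in $L^2$, and has the required end states.

**Step 3: gradients.** We have $\sum_j|w_{j+1}-w_j|^2\le C$ and $H_N\le C/L$, and the flow is supported in $|z|\le4L$. So the gaps contribute at most $C/\eta=Cd^{-2}$ to $\int yw_y^2$.

The first term of $\psi'$ gives $|w_y|\le Cd^{-2}$, on a set of thickness $Cd^2/\tau$ and for a time $\tau$. It contributes $Cd^{-2}$. The second term contributes $O_*(1/d)$.

The terms containing $v$ contribute at most $Cd^{-2}\int L^2(1+k^2)\,dt$. This is $O(d^{-2})$, since $k\neq0$ only when $L=O(\varepsilon)$, which lasts a time $O(\varepsilon)$. As $\mu d^{-2}=\varepsilon$, the first term of (11) is $O(\varepsilon)$.

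**Step 4: the swirl error.** By (12), $y^{1/2}v$ is transported exactly unless $\dot\alpha\ne0$ or $\dot k\neq0$. These two cases occur on disjoint time intervals of length $O(\varepsilon)$, on which $s=1$.

On both intervals $\int D_t(\alpha\Phi_k)\,d\xi=0$, by (10) and because the field (12) is divergence free. So $\mathcal G$ is supported in the band, and
$$\iint\frac{\mathcal G^2}{y^2}\,dy\,dz\le Cd^2\,\mathcal I,\qquad\mathcal I=\int\sup_\xi\Big|\int_{-\infty}^\xi D_t(\alpha\Phi_k)\,d\xi'\Big|^2d\zeta .$$

If $\dot\alpha\ne0$, then $k=\varepsilon^{-3/2}$, and integration by parts gives $\mathcal I\le C\dot\alpha^2/k^2\le C\varepsilon$.

If $\dot k\ne0$, the phases of $\Phi_k$ are transported wherever $\chi_2=1$. Hence
$$|D_t\Phi_k|\le C|\dot k|\big(|A'|/\omega+\varepsilon^{-3/2}A\,\mathbf 1_{|\zeta|\ge1-1/\omega}\big).$$
Since $\dot k^2\le C\varepsilon^{-5}$, this gives $\mathcal I\le C\varepsilon^{-5}\omega^{-2}(\log(1/d)+\varepsilon^{-3})\le C\varepsilon^2$.

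The second term of (11) is therefore at most $C\mu^{-1}d^2\cdot\varepsilon\cdot\varepsilon=C\varepsilon$.

**Step 5: the axial error.** By Lemma 5, $F=O_*(1)$ in the gaps outside the band. Their contribution to $\mathcal F$ is $O_*(\min(y,\eta))$, whose square divided by $y$ is $O_*(d^2)$.

In the band, $F=O_*(1+|\Upsilon''|)$, by (12) and the bound $|\partial_\zeta\Phi_k^2|\le C\omega$. So the band contributes $O_*(d)$ to $\mathcal F$.

Below the band, (10) gives
$$P_z=-\frac{\alpha^2}{L_0s^2}(A^2)'(\zeta/s)+O_*(d).$$
For $|\zeta|\le s(1-2d^2)$ the main term is $-\ddot L\zeta$, which cancels $D_tw$. Outside the band and the gaps, $|F|\le C$, and $F=0$ for $y\ge C/L$. Thus in a half-cycle
$$\frac{\mathcal F^2}y\le\frac CL\ \text{ everywhere},\qquad\frac{\mathcal F^2}y=O_*(d^2)\ \text{ if }|\zeta|\le s(1-2d^2),\ Ly\le1+7d. \tag{13}$$

The second bound holds for all $y$ if $|\zeta|\le s(1-2d^2)$ and $L\sum h_j=1+7d$. It also holds for all $y$ if every $h_j$ vanishes at the given $z$. For $t\ge\tau$ these two cases cover all $\zeta$ outside a set of measure $O(\tau)$.

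During the crossing, $\ddot M=0$ and $|\ddot L|\le C/\varepsilon$. So $|F|\le C/(N\varepsilon)\le C\varepsilon^2$ in the layers, and $\mathcal F^2/y\le C\varepsilon^4/L$, for a time $O(\varepsilon)$. Using $dz=L\,d\zeta$, we obtain over the whole cycle
$$\iint\sup_y\frac{\mathcal F^2}y\,dz\,dt\le C\varepsilon^5. \tag{14}$$

Let $\mathcal B$ be the union of the following three sets.

- The gaps. By (14) they contribute at most $C\mu^{-1}N\eta\,\varepsilon^5\le C\varepsilon$ to (11).
- The set $\{|\xi|\le5,\ |\zeta|\le s\}$ in each half-cycle. Its thickness is $O_*(d)$, so by (13) it contributes $\mu^{-1}O_*(d^3)=O_*(d)$.
- The set $\{t\le\tau,\ \xi\in\operatorname{supp}\Upsilon'',\ |\zeta|\le s(1+\tau/N)\}$ in each half-cycle. Its thickness is at most $Cd^2/\tau$, so by (13) it contributes at most $C\mu^{-1}d^2(\tau/N+O_*(d^2))$.

Outside $\mathcal B$ we have $v=w_y=0$. Taking $J$ large proves (11). ∎

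We now pass to a three-dimensional column of aspect ratio $\delta$. Let $\mathbb P$ be the Leray projector.

**Lemma 11.** There is an absolute $K_1$ with the following property. Suppose $\delta\le\varepsilon^{K_1}$ and $\log(1/\delta)\le1/\varepsilon$. Then there is a smooth, divergence-free $U$, supported in $|x|\le C$, which equals $v(r^2/2\delta^2,z,t)e_\theta$ at both end times and solves the Euler equations with a force $g+g'$, where
$$\mu\delta^2\|\nabla U\|^2_{L^2_tL^2_x}+\frac{\|g\|^2_{L^2_t\dot H^{-1}}}{\mu\delta^2}\le C\varepsilon\delta^2,\qquad\|U(t)\|_2\le C\delta,\qquad\|\mathbb Pg'(t)\|_{L^\infty\cap H^1}\le\delta^{1.05}. \tag{15}$$

*Proof.* Now let $y=r^2/(2\delta^2)$. Write $X\lesssim Y$ for $|X|\le C\varepsilon^{-K}Y$ with $K$ independent of $K_1$. This notation absorbs factors $\log(1/\delta)$.

**The axisymmetric part.** Let $U^0$ have swirl $v$ and Stokes stream function $\delta^2\psi\,\chi(r)$. With pressure $P$, its Euler residual is
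$$r^{-1}\partial_r(\delta^2\mathcal F)\,e_z+Ge_\theta+\mathsf r.$$
Here $\mathsf r$ consists of the radial acceleration and the cutoff terms, and $\mathsf r\lesssim\delta^2/r$.

By (11), $U^0$ satisfies the bounds on $U$ in (15), because the entries of $\nabla U^0$ not controlled by (11) have $L^2$ norm $\lesssim\delta$. Moreover,
$$Ge_\theta=\operatorname{div}\Big(\frac{\delta\,\mathcal G}{\sqrt2\,y}(e_r\otimes e_\theta+e_\theta\otimes e_r)\Big).$$
So by (11) this term satisfies the bound required of $g$.

**Splitting the axial force.** Put $r_0=\delta^{0.45}$ and $\chi_0=\chi(r/r_0)$. Let $\mathcal B'$ be the union of $\mathcal B$, the axis $y=0$ and the two end times. Let $\iota$ be a high power of $\varepsilon$. Mollify the indicator of $\{\operatorname{dist}((y,z,t),\mathcal B')>2\iota\}$ at scale $\iota$, and multiply by a fixed cutoff in $z$ equal to $1$ on the support of the flow. Call the result $\chi_*$.

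The set $\mathcal B$ consists of $O(N)$ regions bounded by graphs with Lipschitz constants $\lesssim1$, and $\mathcal F^2/y\lesssim1/(1+y)$. Replacing $\mathcal B$ by $\{\chi_*\ne1,\ r\le4r_0\}$ therefore increases $\int_{\mathcal B}\mathcal F^2/y$ by $\lesssim\iota$. Choose $\iota$ so that this increase is at most $\mu\varepsilon$. Split
$$\mathcal F=\chi_0^2\chi_*^2\mathcal F+\chi_0^2(1-\chi_*^2)\mathcal F+(1-\chi_0^2)\mathcal F. \tag{16}$$
The force due to the middle term is the divergence of a tensor of size $\delta^2\chi_0^2(1-\chi_*^2)|\mathcal F|/r$. By (11) it satisfies the bound required of $g$.

Define
$$g'=r^{-1}\partial_r\big(\delta^2(1-\chi_0^2)\mathcal F\big)e_z+(1-\chi_0)\mathsf r.$$
For $r\ge r_0$, the functions $\psi$ and $\mathcal F$ do not depend on $y$. Hence $\|g'\|_{L^\infty\cap H^1}\lesssim\delta^2r_0^{-2}=\delta^{1.1}$ and $\nabla g'\lesssim1$. The boundedness of $\mathbb P$ on $L^{100}$ and the inequality $\|h\|_\infty\le C\|h\|_{100}^{0.97}\|\nabla h\|_{100}^{0.03}$ give the last bound in (15), for large $K_1$.

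**The oscillating field.** It remains to cancel the first term of (16). Let $\varkappa=\lceil\delta^{-0.45}\rceil$, and define
$$\mathsf a=\delta^{0.99}r^{-1/2}\chi_0\chi_*,\qquad\mathsf b=-2\delta^{1.01}r^{-1/2}\chi_0\chi_*\mathcal F,\qquad\mathsf c=-\frac{\partial_r(r\mathsf b)+r\partial_z\mathsf a}\varkappa,$$
$$W=(\mathsf be_r+\mathsf ae_z)\cos\varkappa\theta+\mathsf c\,e_\theta\sin\varkappa\theta,\qquad U=U^0+W.$$
Then $\operatorname{div}W=0$, $W$ vanishes at the end times, and $\delta\lesssim r\le4r_0$ on its support. The operators $r\partial_r$, $\partial_z$ and $\partial_t$ preserve the sizes of the coefficients, in the sense of $\lesssim$. Hence $\|W\|_2\lesssim\delta^{1.2}$ and $\|\nabla W\|_2\lesssim\varkappa\delta^{0.49}\lesssim\delta^{0.04}$, which are admissible in (15).

If the cylindrical components of a field $h$ have angular frequency $\varkappa$ or $2\varkappa$, integration by parts in $\theta$ gives $\|h\|_{\dot H^{-1}}\le C\|rh\|_2/\varkappa$. We apply this twice.

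- On the support of $W$ we have $v=w_y=0$. There $\nabla U^0\lesssim1$, and $U^0\cdot\nabla$ contains no angular derivative. So $\partial_tW+U^0\cdot\nabla W+W\cdot\nabla U^0\lesssim\delta^{0.99}r^{-1/2}$. Its $\dot H^{-1}$ norm is $\lesssim\delta^{0.99}r_0^{3/2}/\varkappa\le\delta^{2.1}$.
- Because of the factor $1/\varkappa$ in $\mathsf c$, we have $W\cdot\nabla W\lesssim\delta^{1.98}r^{-2}$. Its part of frequency $2\varkappa$ has $\dot H^{-1}$ norm $\lesssim\delta^{2.4}$.

The axisymmetric part of $W\cdot\nabla W$ is
$$\frac{\partial_r(r\mathsf{ab})}{2r}e_z+\tfrac12\partial_z(\mathsf{ab}\,e_r+\mathsf a^2e_z)+\tfrac12\operatorname{div}(\mathsf b^2e_r\otimes e_r+\mathsf c^2e_\theta\otimes e_\theta).$$
Since $r\mathsf{ab}/2=-\delta^2\chi_0^2\chi_*^2\mathcal F$, the first term gives the desired cancellation. The tensor in the last term has $L^2$ norm $\lesssim\delta^{2.02}$.

The middle term and the remaining error $\chi_0\mathsf r$ are $\lesssim\delta^{1.98}/r$ and supported in $r\le4r_0$. Their $L^{6/5}$ norms, and hence their $\dot H^{-1}$ norms, are $\lesssim\delta^{1.98}r_0^{2/3}=\delta^{2.28}$.

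For large $K_1$, all these errors are at most $\delta^2(\mu\varepsilon)^{1/2}$. This proves (15). ∎

*Proof of Theorem 3.* Increase $K_1$ so that $K_1\ge10(2J+2)$. Put
$$l=\tfrac14,\quad a=l^3c_0^{-4J-2},\quad\varepsilon_n=c_0^n,\quad\mu_n=\varepsilon_n^{2J+1},\quad\delta_n=\frac{a^{n/2}}{l^n}=\frac{2^{-n}}{\mu_n}.$$
Choose $c_0<1$ so close to $1$ that $a<1/2$ and $\delta_n\le\varepsilon_n^{K_1}$. Lemma 11 then gives fields $U_n$ for all large $n$. Let $V_n=(al)^{-n/2}$ and $\tau_n=l^n/V_n$, so that
$$V_n^2l^{3n}=\delta_n^{-2},\qquad V_nl^n=(\mu_n\delta_n^2)^{-1}. \tag{17}$$

On consecutive intervals $I_n=[t_n,t_{n+1}]$, $n\ge n_0$, with $t_{n_0}=0$, set
$$\bar u=V_nU_n\big(x/l^n,(t-t_n)/\tau_n\big).$$
The end states match by Proposition 10. Also $t_n\uparrow T$, with $T-t_n\le C\tau_n$. Let $\bar g$ and $\bar g'$ be the rescaled forces. By (15) and (17),
$$\|\bar u(t)\|_2\le C,\qquad\int_{I_n}\big(\|\nabla\bar u\|_2^2+\|\bar g\|_{\dot H^{-1}}^2\big)\le C\varepsilon_n.$$

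Put $Z_n(t)=-\int_{I_n\cap[0,t]}\mathbb P\bar g'$, which vanishes for $t\le t_n$. On $(0,T)$, (15) and (17) give
$$\|Z_n\|^2_{L^\infty_tL^2_x}+\|\nabla Z_n\|^2_{L^2_tL^2_x}+\|Z_n\|^2_{L^2_tL^\infty_x}\le C\delta_n^{0.1}/\mu_n\le C\varepsilon_n .$$
With $Z=\sum_{n\ge n_0}Z_n$, the field $u=\bar u+Z$ solves the Navier–Stokes equations on $[0,T)$ with force
$$f=\bar g+\operatorname{div}(Z\otimes\bar u+\bar u\otimes Z+Z\otimes Z)-\nu\Delta u .$$
Hence $\|f\|_{L^2_t\dot H^{-1}}+\|\nabla u\|_{L^2_tL^2_x}\le C\varepsilon_{n_0}^{1/2}$.

On $[0,T)$, $u$ is locally Lipschitz in time with values in every $H^k$, so the energy equality holds there. The support of $\bar u(t)$ shrinks to a point as $t\uparrow T$. Thus $u(t)\rightharpoonup u(T):=Z(T)$, and $\|u(T)\|_2\le C\varepsilon_{n_0}^{1/2}$.

Continue $u$ after $T$ by any unforced Leray–Hopf solution. By weak lower semicontinuity of the norm, the result satisfies (2). Finally, $u(0)\in C_c^\infty$, and $\|u(0)\|_2^2\to16\pi/3\in(16,25)$ as $n_0\to\infty$. Taking $n_0$ large completes the proof. ∎
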